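# Certifying the False Discovery Proportion of Variable Selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a finite-sample upper confidence bound for the number of noise variables selected by the Lasso, forward stepwise regression, and any other procedure that rules out its unselected variables one at a time. The bound is computed from one unmodified fit. It is valid for every full-rank design in the Gaussian linear model, and for every response distribution in the model-X setting with Gaussian, Ising or hidden Markov features. It holds simultaneously over a grid of tuning parameters, which may therefore be chosen by cross-validation or chosen to control the false discovery rate. We also prove a matching inequality in the other direction. Apart from two explicit bias terms, the bound exceeds the realized false discovery proportion of a model of size $R$ by $O(\sqrt{\Lambda/R})$, where $\Lambda$ is the largest eigenvalue of the correlation matrix of the least squares estimates. In the worst case, no method can do without the condition $R\gg\Lambda$. We assume no stability of the selection procedure, and we handle dependence through the solution of the Kadison–Singer problem.

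## 1 Introduction

An analyst who runs the Lasso or forward stepwise regression (FS) obtains a path of fitted models and must choose one. Cross-validation estimates how well each model predicts, but not how many of its variables are noise. That number can be large even when the features are independent and the signals are strong (Su et al., 2017; Su, 2018).

Methods with error guarantees mostly answer other questions. Knockoffs (Barber and Candès, 2015; Candès et al., 2018), conditional calibration (Fithian and Lei, 2022) and dummy-based selectors (Koka et al., 2026) control the false discovery rate (FDR) of a rejection set of their own making. Selective sequential tests (Fithian et al., 2015) define errors relative to the models on the path. Post hoc bounds (Goeman and Solari, 2011; Blanchard et al., 2020) apply to any set, but are only as powerful as the tests behind them, and the usual $t$-tests can miss signals that FS finds easily. Even the Benjamini–Hochberg procedure can lose FDR control for correlated two-sided Gaussian tests (Dobriban, 2026; Lei, 2026).

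Luo, Fithian and Lei (2024), henceforth LFL, addressed the analyst's question directly with an FDR estimator that has non-negative bias for any selection procedure. A guarantee on the mean, however, does not bound the false discovery proportion (FDP) in the data at hand. Nor does it cover a model chosen by looking at the estimate. Their variance bound treats the Lasso with block-orthogonal designs, and rests on each variable affecting the selection of only a few others. FS has no such property in general, since one changed step can alter all later ones.

In this work we replace stability by a structural property that we call *separability*: once the selected variables are known, each remaining variable is excluded by a condition on that variable alone. The Lasso, the elastic net, FS, least angle regression, boosting and regression trees are all separable. For every separable procedure we obtain:

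1. a finite-sample confidence bound for the realized FDP, and a tuning rule that controls the FDR while returning an actual model from the path (Theorem 2.1 and Corollary 2.1);
2. a finite-sample bound on how conservative this is, with conditions under which the tuning rule matches an oracle that knows every FDP (Theorem 3.1 and Corollary 3.1);
3. a converse showing that the condition on the design is sharp in the worst case (Proposition 3.2).

To our knowledge, no earlier bound for these procedures is both valid in finite samples and asymptotically exact under general correlated designs.

Several ingredients come from earlier work. Our estimator is a modification of that of LFL, which extends Storey (2002). Storey et al. (2004) passed from estimation to control for independent $p$-values, and our bound has the same shape as those of Katsevich and Ramdas (2020). The optimality conditions of the Lasso were used by Lee et al. (2016) for conditional inference, by Breheny (2019) to estimate a marginal FDR, and by Liu et al. (2022) to avoid refitting. For independent inputs, properties close to separability underlie the sampling lemma of Gärtner and Welzl (2001), the convex hull estimator of Baldin and Reiß (2016) and the compression bounds of Campi and Garatti (2023). Removing dependence by adding Gaussian noise is the Hubbard–Stratonovich transformation, which also underlies fixed-X knockoffs (Li and Fithian, 2021). We combine classes of independent variables as in Janson (2004).

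### 1.1 FDP bounds in the Gaussian linear model

Let $Y\sim\mathcal N(X\theta,\sigma^2I_n)$, where $X\in\mathbb R^{n\times d}$ is fixed and has full column rank. We take $\sigma$ as known until Section 3.3. Write $\mathcal H_0=\{j:\theta_j=0\}$. For a selected set $\mathcal R$, let
$$R=|\mathcal R|,\qquad V=|\mathcal R\cap\mathcal H_0|,\qquad \mathrm{FDP}=V/(R\vee1),\qquad \mathrm{FDR}=\mathbb E[\mathrm{FDP}].$$

Let $\hat\theta$ be the least squares estimate, $\tau_j=((X^\top X)^{-1})_{jj}^{-1/2}$, and $z_j=\tau_j\hat\theta_j/\sigma$. Let $\Omega$ be the correlation matrix of the $z_j$, and $\Lambda$ its largest eigenvalue. If the columns of $X$ have unit norm, then $\Lambda\le1/\lambda_{\min}(X^\top X)$.

Fix $\zeta\in(0,1)$ and $\varepsilon\in(0,3]$, and put $z_\zeta=\Phi^{-1}(1-\zeta/2)$. We perturb each $z$-score,
$$\tilde z_j=\frac{z_j-\sqrt\varepsilon\,\eta_j}{\sqrt{1+\varepsilon}},\qquad \eta_j\sim\mathcal N(0,1),$$
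and let $p_j$ be the two-sided $p$-value of $\tilde z_j$.

Now fit the Lasso with penalty $\lambda$, and let $c_j$ be the inner product of $X_j$ with the residual. On the scale of $\tilde z_j$, an unselected variable stays unselected on the interval
$$I_j=\tilde z_j+\frac{\sqrt{1+\varepsilon}}{\sigma\tau_j}\,[-\lambda-c_j,\ \lambda-c_j].\tag{1}$$
With $\xi\sim\mathcal N(0,1)$, our estimate of $V$ is
$$\widehat V=\sum_{j=1}^d\mathbb E_\eta\left[w_j\,\frac{\mathbf 1\{p_j>\zeta\}}{1-\zeta}\right],\qquad
w_j=\begin{cases}1,&j\in\mathcal R,\\[2pt] \left(1-\dfrac{1-\zeta}{\mathbb P(|\xi|<z_\zeta\mid \xi\in I_j)}\right)_+,&j\notin\mathcal R.\end{cases}\tag{2}$$
Here $\mathbb E_\eta$ averages over the added noise, so $\widehat V$ is not randomized. Theorem 2.1 implies that, for $\zeta\le1/2$, any $s\in(0,1/2]$, and every $X$, $\theta$ and $\lambda$,
$$\mathbb P\left(V\le(1+2s)\widehat V+\left\lceil\frac{9\Lambda}{\varepsilon^2}\right\rceil\frac{\log(1/\alpha)}{\log(1+s)}\right)\ge1-\alpha .$$
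The remainder term involves neither $n$ nor $d$.

Section 2 gives the general construction and proves its validity. Section 3 studies its accuracy, Section 4 covers computation, and Section 5 concludes.

## 2 General formulation of our bound

### 2.1 Notation and statistical assumptions

The selection procedure takes inputs $Z=(Z_1,\dots,Z_d)$, one for each variable, together with side information $O$. The inputs lie in a common Euclidean space. In the linear model $Z_j$ is a multiple of $X_j^\top Y$. In the model-X setting $Z_j$ is the column $X_j$, and $O$ contains $Y$. Let $\mathcal H_1=[d]\setminus\mathcal H_0$. For a measure $Q$ we write $Q(f;A)=\int_Af\,dQ$, omitting $A$ when it is the whole space. All maps are assumed jointly measurable.

**Assumption 2.1 (pairwise reference law).** Given $(O,Z_{\mathcal H_1})$, the null inputs $Z_{\mathcal H_0}$ have the same conditional law as under
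$$Q(dz)\propto\exp\Big(-\frac12\sum_{j,k}J_{jk}\langle z_j,z_k\rangle\Big)\prod_j\nu_j(dz_j).\tag{3}$$
Here $J$ is symmetric with zero diagonal, and each $\nu_j$ has a finite Laplace transform. Both are known and may depend on $O$.

In the Gaussian linear model $J=\Omega-I$ (Section 2.5). Dependence enters our results only through a pair $(m,\varepsilon)$, with $\varepsilon\ge0$, that satisfies the next condition.

**Condition 2.1 (paving).** The set $[d]$ can be partitioned into $m$ classes such that $J_{CC}\preceq\varepsilon I$ for every class $C$.

The analyst needs to know only that such a partition exists. The following consequence of Marcus, Spielman and Srivastava (2015) is proved in Appendix A.

**Proposition 2.1.** *If $-aI\preceq J\preceq bI$ with $a>0$, then Condition 2.1 holds for every $m\ge1$ with*
$$\varepsilon=2\sqrt{a(a+b)/m}+(a+b)/m .$$
*In particular, if $J=\Omega-I$ for a correlation matrix $\Omega$ with largest eigenvalue $\Lambda$, it holds for every $\varepsilon\in(0,3]$ with $m=\lceil9\Lambda/\varepsilon^2\rceil$.*

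Structured problems allow smaller constants. We may always take $\varepsilon=0$ with $m$ the chromatic number of the graph of $J$. For a block-orthogonal design this is at most the largest block size.

### 2.2 Separable selection procedures

**Definition 2.1.** A procedure $z\mapsto\mathcal R(z)\subseteq[d]$, which may depend on $O$, is *separable* if it has two properties.

- **(S1)** For every $S\subseteq[d]$ and every $z_S$, the set $\{z_{-S}:\mathcal R(z)=S\}$ is empty or is a Cartesian product $\prod_{j\notin S}A_j(S,z_S)$.
- **(S2)** If $z$ and $z'$ agree on $\mathcal R(z)\cup\mathcal R(z')$, then $\mathcal R(z)=\mathcal R(z')$.

Define the *exclusion set* $A_j=\{u:j\notin\mathcal R(u,Z_{-j})\}$, where $u$ replaces the $j$th input. By (S1) and (S2), $A_j=A_j(\mathcal R,Z_{\mathcal R})$ whenever $j\notin\mathcal R$.

**Example 2.1 (convex penalties).** Let $\mathcal R$ be the support of the minimizer of a convex differentiable loss of $X\beta$ plus $\sum_j\mathrm{pen}_j(\beta_j)$, with each $\mathrm{pen}_j$ convex. Suppose the minimizer is unique on every subset of the variables.

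Given $(S,z_S)$, solve the problem restricted to $S$. Then $\mathcal R(z)=S$ exactly when this solution has support $S$ and every $j\notin S$ satisfies its optimality condition. That condition involves only $z_j$, $z_S$ and $O$, which gives (S1). In (S2), both solutions solve the same problem restricted to $\mathcal R(z)\cup\mathcal R(z')$, so they coincide.

When Lasso solutions are not unique, the residual still is. The same argument then applies to the set $\{j:|c_j|=\lambda\}$.

**Example 2.2 (greedy procedures).** Suppose that at each step every variable receives a score computed from its own input, from $O$, and from the earlier winners and their inputs. The highest score wins, with ties broken by index. The run stops after a set number of steps, or when no score exceeds a threshold. Let $\mathcal R$ be the set of all winners.

Given $(S,z_S)$, run the procedure on $S$ alone. Then $\mathcal R(z)=S$ exactly when this run uses all of $S$ and no $j\notin S$ would have won at any step. This gives (S1). In (S2), both runs equal the run restricted to $\mathcal R(z)\cup\mathcal R(z')$. The example covers FS in any regression model, least angle regression, componentwise boosting and, in the model-X setting, the variables used by a tree.

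### 2.3 FDP estimation and control

Fix $(m,\varepsilon)$ satisfying Condition 2.1, and fix $\zeta\in(0,1)$.

*Step 1: A null law for each input.* With $\eta_j$ standard Gaussian and independent of the data, put
$$h_j=\varepsilon Z_j-\sum_kJ_{jk}Z_k+\sqrt\varepsilon\,\eta_j,\qquad
Q_j(du)\propto e^{\langle h_j,u\rangle-\varepsilon\|u\|^2/2}\,\nu_j(du).\tag{4}$$
By Bayes' rule, for null $j$ this is the law of $Z_j$ given $S_j^+=(O,Z_{-j},\sqrt\varepsilon Z_j+\eta_j)$. Thus we add a noisy copy of $Z_j$ to the statistic on which LFL condition.

*Step 2: A test.* Choose $\psi_j=\psi_j(Z_j;h_j,O)\in[0,1]$ with $Q_j(\psi_j)=1-\zeta$, and set $\phi_j=\psi_j/(1-\zeta)$. The usual choice is $\psi_j=\mathbf 1\{p_j>\zeta\}$.

*Step 3: A weight.* For $j\in\mathcal R$ set $w_j=1$. For $j\notin\mathcal R$ set
$$a_j=Q_j(\phi_j;A_j)/Q_j(A_j),\qquad w_j=(1-1/a_j)_+,$$
with $w_j=0$ if $Q_j(\phi_j;A_j)=0$. Our estimator is
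$$\widehat V=\sum_{j=1}^d\mathbb E_\eta[v_j],\qquad v_j=w_j\phi_j\ge0.\tag{5}$$
Write $\widehat V=\widehat V_0+\widehat V_1$ for its null and signal parts, and let $\omega=\zeta/(1-\zeta)$.

**Theorem 2.1.** *Suppose Assumption 2.1 and Condition 2.1 hold and $\mathcal R$ is separable. For $0<s<1/\omega$, let $\kappa=-\omega^{-1}\log(1-s\omega)$. Then*
$$\mathbb E\exp\left(\frac{V\log(1+s)-\kappa\widehat V_0}{m}\right)\le1 .$$
*The same inequality holds with $\widehat V$ in place of $\widehat V_0$.*

*Proof.* We condition on $O$ throughout. Fix a class $C$ of the partition and let $N=C\cap\mathcal H_0$.

*Decoupling.* The matrix $G=\varepsilon I-J_{CC}$ is positive semidefinite with diagonal entries $\varepsilon$. Let $(\gamma_j)_{j\in C}$ be centered Gaussian with $\mathrm{Cov}(\gamma_j,\gamma_k)=G_{jk}I$, independent of the data. Use $\gamma_j$ in place of $\sqrt\varepsilon\,\eta_j$ in (4). Each $\gamma_j$ has the correct marginal law and $v_j$ involves no other $\gamma_k$, so $\mathbb E[v_j\mid Z]$ is still the $j$th term of (5).

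Put $U=GZ_C+\gamma$, so that $h_C=U-J_{C,-C}Z_{-C}$. Given $Z$, the density of $U$ with respect to the law of $\gamma$ is $\exp(\langle U,Z_C\rangle-\frac12\langle Z_C,GZ_C\rangle)$. Multiply this by (3). Since $J_{CC}+G=\varepsilon I$, the part of the exponent that involves $z_C$ becomes
$$\sum_{j\in C}\big(\langle h_j,z_j\rangle-\varepsilon\|z_j\|^2/2\big).$$
Hence, given $\mathcal F=\sigma(Z_{-N},h_C)$, the inputs $(Z_j)_{j\in N}$ are independent with laws $Q_j$.

*Conditioning on the fit.* Write $\mathbb E'$ for expectation given $\mathcal F$, and let $T=(\mathcal R,Z_{\mathcal R})$. By (S1), conditioning further on $T$ restricts the unselected inputs to a product set. So $(Z_j)_{j\in N\setminus\mathcal R}$ remain independent, with laws $Q_j(\cdot\mid A_j)$. Under these laws $\phi_j$ has mean $a_j$, and $v_j$ has mean $(a_j-1)_+$.

We have $\phi_j\le1+\omega$. For $j\notin\mathcal R$ this gives $w_j\le\zeta$ and $v_j\le\omega$. All factors below are therefore positive, and
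$$\begin{aligned}
1&=\mathbb E'\prod_{j\in N}\big(1+s(1-\phi_j)\big)\\
&=\mathbb E'\prod_{j\in N\cap\mathcal R}\big(1+s(1-\phi_j)\big)\prod_{j\in N\setminus\mathcal R}\big(1-s(a_j-1)\big)\\
&\ge\mathbb E'\prod_{j\in N\cap\mathcal R}\big(1+s(1-\phi_j)\big)\prod_{j\in N\setminus\mathcal R}\big(1-s(a_j-1)_+\big)
=\mathbb E'\prod_{j\in N}(1+sg_j),
\end{aligned}$$
where $g_j=\mathbf 1\{j\in\mathcal R\}-v_j\in[-\omega,1]$.

By concavity, $\log(1+sg)\ge g\log(1+s)$ on $[0,1]$ and $\log(1+sg)\ge\kappa g$ on $[-\omega,0]$. Since $\kappa\ge s\ge\log(1+s)$, in both cases
$$\log(1+sg_j)\ge\mathbf 1\{j\in\mathcal R\}\log(1+s)-\kappa v_j .$$
Let $\Gamma_C$ be the sum of the right side over $j\in N$. We have shown that $\mathbb Ee^{\Gamma_C}\le1$.

*Combining the classes.* We have $V\log(1+s)-\kappa\widehat V_0=\sum_C\mathbb E[\Gamma_C\mid Z]$. By Jensen's inequality,
$$\mathbb E\exp\Big(\frac1m\sum_C\mathbb E[\Gamma_C\mid Z]\Big)\le\frac1m\sum_C\mathbb Ee^{\Gamma_C}\le1.\tag{6}$$
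The last claim follows from $\widehat V\ge\widehat V_0$. ∎

Now let $\mathcal R^{(1)},\dots,\mathcal R^{(L)}$ be separable procedures fixed in advance, such as the Lasso on a grid of penalties or the steps of FS. For $\alpha\in(0,1)$ define
$$x=\log(L/\alpha),\qquad \overline V^{(l)}=\frac{\kappa\widehat V^{(l)}+mx}{\log(1+s)}.\tag{7}$$

**Corollary 2.1 (simultaneous bounds and FDR control).** *With probability at least $1-\alpha$, $V^{(l)}\le\overline V^{(l)}$ for all $l$. Any data-dependent rule that reports either the empty model or a model with $\overline V^{(l)}\le qR^{(l)}$ satisfies*
$$\mathbb P(\mathrm{FDP}>q)\le\alpha\qquad\text{and}\qquad\mathrm{FDR}\le q\,(1+\alpha/x).$$

*Proof.* Let $M=\max_l\{V^{(l)}\log(1+s)-\kappa\widehat V^{(l)}\}/m$. Theorem 2.1, Markov's inequality and a union bound give $\mathbb P(M>t)\le Le^{-t}$. Taking $t=x$ proves both probability bounds. The reported model has $\mathrm{FDP}\le q\max(1,M/x)$, and $\mathbb E(M-x)_+\le Le^{-x}=\alpha$. ∎

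Running the rule at $q/(1+\alpha/x)$ therefore controls the FDR at level $q$.

**Remark 2.1.** Tests may use the other variables to gain power. Split the variables into $K$ folds, and let $\psi_j$ also depend on the inputs outside the fold of $j$. After intersecting the folds with the classes, the proof applies with $Km$ in place of $m$.

### 2.4 Understanding our method

About a fraction $\zeta$ of the noise variables have $p_j\le\zeta$. Given the fit, each unselected noise variable follows a known truncated law, so we can compute its chance of having $p_j\le\zeta$. That chance is typically a little below $\zeta$. The missing small $p$-values must belong to selected noise variables, and the terms $j\notin\mathcal R$ in (5) add up this deficit. The terms $j\in\mathcal R$ count the selected variables whose $p$-values are large.

For a comparison with LFL, let $\pi_j=Q_j(A_j^c)$ be the null probability of selection and let $\pi_j^+=Q_j(\phi_j;A_j^c)$. The null mean of $v_j$ given $S_j^+$ is
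$$\pi_j^++Q_j(A_j)(a_j-1)_+=\max(\pi_j,\pi_j^+)\ \in\ \big[\pi_j,\ \pi_j/(1-\zeta)\big].\tag{8}$$
LFL estimate $\mathbb EV$ by $\sum_j\pi_j\phi_j$. If $\varepsilon=0$ and selection forces $p_j\le\zeta$, then $v_j=\pi_j\phi_j$ and the two estimators coincide. Otherwise theirs needs $\pi_j$ for selected variables, which depends on fits that were never run. Ours depends only on the observed fit, which is why no stability is needed.

A conservative mean alone does not give a confidence bound. Take independent null $p$-values, and select $\{j:p_j\le\zeta\}$ if this set has even size and nothing otherwise. With probability tending to $1/2$ as $d\to\infty$, the FDP is $1$ while the LFL estimate is $0$. This procedure violates (S1).

### 2.5 Example model assumptions

**Example 2.3 (Gaussian linear model).** Put $Z_j=X_j^\top Y/(\sigma\tau_j)$. When $\theta=0$, $Z$ is centered Gaussian with precision matrix $\Omega$. This is (3) with $J=\Omega-I$ and $\nu_j=\mathcal N(0,1)$. A general $\theta$ tilts the density by $\exp(\theta^\top X^\top Y/\sigma^2)$, a function of $Z_{\mathcal H_1}$, so Assumption 2.1 holds.

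Here $Q_j=\mathcal N(h_j/(1+\varepsilon),1/(1+\varepsilon))$. Since $(\Omega Z)_j=z_j$, standardizing $Z_j$ under $Q_j$ gives $\tilde z_j$. The exclusion set becomes (1), and (5) becomes (2).

**Example 2.4 (model-X setting).** Put $Z_j=X_j\in\mathbb R^n$ and $O=Y$, and suppose $Y$ is independent of $X_{\mathcal H_0}$ given $X_{\mathcal H_1}$. Nothing else is assumed about $Y$, and $d$ may exceed $n$.

- For centered Gaussian features, rescale the columns so that the precision matrix $\Omega$ has unit diagonal. Then $J=\Omega-I$ and $\nu_j=\mathcal N(0,I_n)$.
- For Ising features at any temperature, $-J$ is the interaction matrix and $\nu_j$ carries the external field.
- For hidden Markov features, draw the hidden states from their law given $X$ and add them to $O$. Then $J=0$, so we may take $m=1$ and $\varepsilon=0$.

## 3 Accuracy of the bound

### 3.1 Theoretical bound for the excess

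Let $V_+=\sum_{j\in\mathcal R\cap\mathcal H_0}\mathbb E_\eta[\psi_j]\le V$ count the selected noise variables with large $p$-values.

**Theorem 3.1 (finite-sample accuracy).** *In the setting of Corollary 2.1, let $\zeta\le1/2$ and $s\le1/2$. With probability at least $1-2\alpha$, all $L$ procedures satisfy*
$$0\ \le\ \overline V-V\ \le\ 6sV+\frac{4mx}{s}+2\omega V_++2\widehat V_1 .$$
*In particular, if $r\ge4mx$ and $s=\sqrt{mx/r}$, then on the same event every model with $R\ge r$ satisfies*
$$0\ \le\ \frac{\overline V}{R}-\mathrm{FDP}\ \le\ 10\sqrt{\frac{m\log(L/\alpha)}{r}}+\frac{2\omega V_++2\widehat V_1}{R}.\tag{9}$$

The proof is in Appendix B. Its idea is to withdraw noise variables from the competition at random. By (S2), at most one fit is consistent with the variables that remain. Summing the probabilities of these disjoint events gives an exponential inequality opposite to Theorem 2.1.

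The last term in (9) holds the two biases. The first is at most $2\omega$. The second comes from signals, and a signal contributes little if it is strong or if it would rarely be selected under its null law.

**Proposition 3.1.** *In the Gaussian linear model, let $\mu_j=\tau_j\theta_j/\sigma$ and $\tilde\mu_j=|\mu_j|/\sqrt{1+\varepsilon}$. For any separable procedure,*
$$\mathbb Ev_j\le\frac1{1-\zeta}\min\Big\{\Phi(z_\zeta-\tilde\mu_j),\ \ e^{\tilde\mu_jz_\zeta-\tilde\mu_j^2/2}\,\mathbb E\pi_j\Big\}.$$

*Proof.* Given $S_j^+$, we have $\tilde z_j\sim\mathcal N(\pm\tilde\mu_j,1)$. The first bound follows from $v_j\le\phi_j$. For the second, $v_j$ vanishes unless $|\tilde z_j|<z_\zeta$. On that set the likelihood ratio to the null is at most $e^{\tilde\mu_jz_\zeta-\tilde\mu_j^2/2}$, and (8) bounds the null mean. ∎

**Corollary 3.1 (asymptotic exactness).** *Consider any sequence of Gaussian linear models and separable procedures. Fix $\varepsilon\in(0,3]$, and take $m=\lceil9\Lambda/\varepsilon^2\rceil$ and $s=\sqrt{mx/r}$. Suppose $\alpha\to0$, $\zeta\to0$, and*
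$$\Lambda\log(L/\alpha)=o(r),\qquad|\mathcal H_1|=O(r),\qquad\min_{j\in\mathcal H_1}\tilde\mu_j-z_\zeta\to\infty .$$
*Then*
$$\max_{l:\,R^{(l)}\ge r}\left|\frac{\overline V^{(l)}}{R^{(l)}}-\mathrm{FDP}^{(l)}\right|\to0\quad\text{in probability}.$$
*Consequently, for any fixed $q'<q$, with probability tending to one every model with $R^{(l)}\ge r$ and $\mathrm{FDP}^{(l)}\le q'$ passes the check $\overline V^{(l)}\le qR^{(l)}$.*

*Proof.* For every $l$, $\widehat V_1^{(l)}\le\sum_{j\in\mathcal H_1}\mathbb E_\eta\phi_j$. This sum does not depend on $l$, and its mean is at most $2\sum_{j\in\mathcal H_1}\Phi(z_\zeta-\tilde\mu_j)=o(r)$. Apply (9). ∎

Since $\zeta$ may vanish arbitrarily slowly, the noncentralities may diverge arbitrarily slowly. The $t$-tests need not be able to locate the signals.

**Example 3.1.** Let $\sigma=1$, and let $X$ consist of mutually orthogonal pairs of unit columns, with inner product $\rho>0$ inside each pair. In $d_1=\lfloor\sqrt d\rfloor$ pairs, give one variable the coefficient $5\sqrt{\log d}$. Choose $\rho$ so that $\mu=5\sqrt{(1-\rho^2)\log d}$ diverges but is $o(\sqrt{\log d})$.

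A threshold on $|z_j|$ that finds a fixed fraction of the signals is at most $\mu+O(1)$. It admits $d^{1-o(1)}$ noise variables, so its FDP tends to one.

For FS, with probability tending to one, each untouched signal pair offers a score above $3\sqrt{\log d}$ and all scores outside such pairs are below $2\sqrt{\log d}$. The first $d_1$ steps thus take one variable from each signal pair. The signal has the larger value of $X_j^\top Y$ in its pair with probability at least $\Phi(\mu/2)$, so the FDP tends to zero. Since $\Lambda<2$, Corollary 3.1 with $r=d_1$ shows that our bound certifies this.

### 3.2 Unfavorable case: equicorrelated estimates

LFL found their estimator to be noisy when the least squares estimates are equicorrelated. In the worst case over signals, such designs limit every method.

**Proposition 3.2.** *For any $1\le\Lambda<d$ there is a design whose matrix $\Omega$ has largest eigenvalue $\Lambda$, with the following property. Let $\mathcal R=[d]$, the output of $d$ steps of FS, and let $B$ be any statistic with $\mathbb P_\theta(V\le B)\ge1-\alpha$ for all $\theta$. If $\mu_j=\mu>0$ for all $j$, so that $V=0$, then*
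$$\mathbb P_\theta(B<R)\le\Phi\Big(\mu\sqrt{R/\Lambda}-\Phi^{-1}(1-\alpha)\Big).$$

*Proof.* Take $(X^\top X)^{-1}=\Omega=(1-\rho)I+\rho\mathbf 1\mathbf 1^\top$ with $\rho=(\Lambda-1)/(d-1)$. At $\theta=0$ we have $V=R$, so $\{B<R\}$ is a level-$\alpha$ test of $\theta=0$. The Mahalanobis distance between $\mathcal N(0,\Omega)$ and $\mathcal N(\mu\mathbf 1,\Omega)$ is $\mu\sqrt{d/\Lambda}$. Apply the Neyman–Pearson lemma. ∎

Suppose $\alpha\to0$ and $R=o(\Lambda\log(1/\alpha))$. Then for some $\mu\to\infty$, the probability that a valid bound certifies even one true discovery tends to zero. For bounded $L$, the condition on $r$ in Corollary 3.1 is therefore of the right order.

### 3.3 Unknown error variance

We maximize over a confidence interval for $\sigma$, as in Berger and Boos (1994). Add the usual estimate $\hat\sigma$, which is independent of $X^\top Y$, to $O$. Use the test
$$\psi_j=\mathbf 1\{|\tau_j\hat\theta_j-e_j|<\hat\sigma\sqrt{1+\varepsilon}\,z_\zeta\},\qquad e_j=\sigma\sqrt\varepsilon\,\eta_j,$$
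whose conditional level is $\zeta(\sigma)=2\Phi(-z_\zeta\hat\sigma/\sigma)$. Let $\overline V(\sigma')$ be the bound (7) computed as if $\sigma=\sigma'$, with level $\zeta(\sigma')$. Put
$$\mathcal I=\big[\hat\sigma/(1+\delta),\ \hat\sigma(1+\delta)\big],\qquad \overline V_*=\sup_{\sigma'\in\mathcal I}\overline V(\sigma').$$
We take $s\le1/2$, and $\zeta$ and $\delta$ small enough that $\zeta(\sigma')\le1/2$ on $\mathcal I$.

**Proposition 3.3.** *With probability at least $1-\alpha-\mathbb P(\sigma\notin\mathcal I)$, $V^{(l)}\le\overline V_*^{(l)}$ for all $l$. If $d\to\infty$, $\delta\log d\to0$, $\delta^2(n-d)\to\infty$, $\zeta\ge1/d$ and $L\le d$, then Corollary 3.1 holds with $\overline V_*$ in place of $\overline V$.*

Here $\mathbb P(\sigma\notin\mathcal I)$ is a known chi-squared probability. A suitable $\delta$ exists whenever $(n-d)/\log^2d\to\infty$. The proof is in Appendix C.

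## 4 Computational details

The partition in Condition 2.1 appears only in the proofs and is never computed. The selection procedure is run once.

In the linear model, the exclusion interval for the Lasso is (1). For FS, let $b_i$ be the winning score at step $i$. Let $c_{ij}$ be the inner product of $X_j$ with the current residual, and $n_{ij}$ the norm of $X_j$ after projecting out the earlier winners. Then $[-\lambda-c_j,\lambda-c_j]$ in (1) is replaced by
$$\bigcap_i\,[-b_in_{ij}-c_{ij},\ b_in_{ij}-c_{ij}].$$

In both cases $w_j$ is explicit in terms of $\Phi$, and each term of (2) is a one-dimensional integral over $\eta_j$. Replacing the integral by any upper approximation preserves validity. When $\varepsilon=0$ no integral is needed.

## 5 Summary and discussion

The realized FDP of the Lasso, FS and other separable procedures can be bounded in finite samples from a single fit. In the linear model the bound is valid for every full-rank design. It is asymptotically exact when the model is large relative to $\Lambda$ and the signal conditions of Corollary 3.1 hold. It can be reported beside a cross-validated model, or used to choose a model with controlled FDR.

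The results have limits. Weak signals make the bound conservative, as they do the estimator of LFL. The general value $m=\lceil9\Lambda/\varepsilon^2\rceil$ may be too large to certify small models, and we have not studied numerical performance. Best subset selection and the thresholded Lasso are not separable in general. The Wishart law is not of the form (3), so the Gaussian graphical model is not covered. It would also be useful to know whether an inequality like Theorem 2.1 holds for all Gaussian designs with $\varepsilon=0$ and $m$ of order $\Lambda$.

## A Existence of the partition

We use the following result.

**Theorem A.1** (Marcus, Spielman and Srivastava, 2015, Corollary 1.5). *Let $u_1,\dots,u_K$ be vectors with $\sum_iu_iu_i^*=I$ and $\|u_i\|^2\le\beta$ for all $i$. For every positive integer $m$ there is a partition of $[K]$ into $m$ classes such that each class $C$ satisfies*
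$$\Big\|\sum_{i\in C}u_iu_i^*\Big\|\le\big(m^{-1/2}+\beta^{1/2}\big)^2 .$$

*Proof of Proposition 2.1.* Write $(aI+J)/(a+b)$ as the Gram matrix of $u_1,\dots,u_d\in\mathbb R^d$. Then $\|u_j\|^2=\beta:=a/(a+b)$ and $\sum_ju_ju_j^\top\preceq I$. Split $I-\sum_ju_ju_j^\top$ into finitely many positive semidefinite rank-one terms of trace at most $\beta$. Apply Theorem A.1 to the enlarged family and discard the added vectors. Each class then satisfies
$$\|aI+J_{CC}\|\le(a+b)\big(m^{-1/2}+\beta^{1/2}\big)^2=a+2\sqrt{a(a+b)/m}+(a+b)/m .$$
For $J=\Omega-I$, take $a=1$ and $a+b=\Lambda$. If $m\ge9\Lambda/\varepsilon^2$ and $\varepsilon\le3$, then $2\sqrt{\Lambda/m}+\Lambda/m\le2\varepsilon/3+\varepsilon^2/9\le\varepsilon$. ∎

## B Proof of Theorem 3.1

We prove the upper bound for a slightly larger statistic, which Appendix C also uses. Put $\tilde v_j=\phi_j$ for $j\in\mathcal R$. For $j\notin\mathcal R$ put
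$$\tilde v_j=\psi_j\min\left\{\omega,\ \frac{Q_j(1-\psi_j;A_j^c)}{Q_j(\psi_j;A_j)}\right\},\tag{10}$$
with $\tilde v_j=0$ if the denominator vanishes.

We claim that $v_j\le\tilde v_j$. For $j\notin\mathcal R$, the bound $w_j\le\zeta$ gives $v_j\le\omega\psi_j$. Moreover, $Q_j(\phi_j)=1$ and $\phi_j\ge\psi_j$ give
$$w_j=\frac{\big(Q_j(1-\phi_j;A_j^c)\big)_+}{Q_j(\phi_j;A_j)}\le\frac{(1-\zeta)\,Q_j(1-\psi_j;A_j^c)}{Q_j(\psi_j;A_j)},$$
which proves the claim.

**Lemma B.1.** *Let $N$ and $\mathbb E'$ be as in the proof of Theorem 2.1. For $0<s<1$,*
$$\mathbb E'\prod_{j\in N\cap\mathcal R}\big(1-s(1-\psi_j)\big)\prod_{j\in N\setminus\mathcal R}(1+s\tilde v_j)\le1 .$$

*Proof.* We work conditionally on $\mathcal F$. The inputs outside $N$ are then fixed, and those in $N$ are independent with laws $Q_j$.

For $S\subseteq[d]$, let $\chi_S$ indicate that the set in (S1) for $(S,Z_S)$ is nonempty and that $Z_k\in A_k(S,Z_S)$ for every $k\notin N\cup S$. Given $\mathcal F$, this is a function of $Z_S$. Write $A_j^S=A_j(S,Z_S)$.

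By (10), the integral of $1+s\tilde v_j$ over $A_j$ is at most $Q_j(A_j)+sQ_j(1-\psi_j;A_j^c)$. By (S1) and Fubini's theorem, the contribution of $\{\mathcal R=S\}$ to the expectation is therefore at most
$$\mathbb E'\Big[\chi_S\prod_{j\in N\cap S}\big(1-s(1-\psi_j)\big)\prod_{j\in N\setminus S}\Big(Q_j(A_j^S)+sQ_j\big(1-\psi_j;(A_j^S)^c\big)\Big)\Big].\tag{11}$$

Given the inputs, withdraw each $j\in N$ independently with probability $s(1-\psi_j)$. Let $E_S$ be the event that:

- $\chi_S=1$;
- no member of $S$ is withdrawn;
- every $j\in N\setminus S$ is withdrawn or has $Z_j\in A_j^S$.

Then (11) is exactly the conditional probability of $E_S$. It suffices to show that these events are disjoint.

Suppose $E_S$ and $E_{S'}$ both occur. Replace each withdrawn input by a point of $A_j^S$ to obtain a vector $z$. By (S1), $\mathcal R(z)=S$. Construct $z'$ with $\mathcal R(z')=S'$ in the same way. No member of $S\cup S'$ is withdrawn, so $z$ and $z'$ agree on $S\cup S'$. By (S2), $S=S'$. ∎

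*Proof of Theorem 3.1.* Put $\ell=\log(1+s)$ and $\ell'=-\log(1-s)$. For $s\le1/2$ we have $\ell\ge2s/(2+s)$ and $\ell'\le s+s^2$. Since $\omega\le1$, convexity gives $\kappa\le\ell'$. Hence
$$\kappa/\ell\le\ell'/\ell\le1+2s\le2,\qquad1/\ell\le5/(4s).\tag{12}$$

By concavity, $\log(1-s(1-\psi_j))\ge-\ell'(1-\psi_j)$. For $j\notin\mathcal R$ we have $\tilde v_j\le1$, so $\log(1+s\tilde v_j)\ge\ell\tilde v_j$. Insert these bounds in Lemma B.1 and combine the classes as in (6). With $W=\sum_{j\in\mathcal H_0\setminus\mathcal R}\mathbb E_\eta\tilde v_j$, we obtain
$$\mathbb E\exp\left(\frac{\ell W-\ell'(V-V_+)}{m}\right)\le1 .$$

By Markov's inequality and a union bound, with probability at least $1-\alpha$ all $L$ procedures satisfy $W\le(1+2s)(V-V_+)+mx/\ell$. On this event,
$$\widehat V_0\le\widetilde V_0:=\sum_{j\in\mathcal H_0}\mathbb E_\eta\tilde v_j=(1+\omega)V_++W\le(1+2s)V+\omega V_++mx/\ell.\tag{13}$$
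By (7), (12) and (13),
$$\overline V\le(1+2s)^2V+2\omega V_++2\widehat V_1+3mx/\ell\le(1+6s)V+2\omega V_++2\widehat V_1+4mx/s .$$
Corollary 2.1 gives $V\le\overline V$ outside a further event of probability at most $\alpha$. Finally, (9) follows from $V\le R$ and $mx/(sR)\le s$. ∎

## C Proof of Proposition 3.3

The event $\{\sigma\in\mathcal I\}$ is determined by $O$, and on it $\overline V_*\ge\overline V(\sigma)$. Corollary 2.1 holds conditionally on $O$, which proves the first claim.

For the second claim, $\delta^2(n-d)\to\infty$ gives $\mathbb P(\sigma\in\mathcal I)\to1$. We work on this event, and all $o(1)$ terms are uniform in $j$, $l$ and $\sigma'\in\mathcal I$.

Use the coordinate $y_j=\tau_j\hat\theta_j-e_j$. With $S_j^+$ held fixed, changing $y_j$ by $t$ changes $X_j^\top Y$ by $\tau_jt/(1+\varepsilon)$. So for a given $e_j$, neither the exclusion set nor the acceptance region depends on $\sigma'$ in this coordinate. The value $\sigma'$ enters only through the law $\mathcal N(0,\varepsilon\sigma'^2)$ of $e_j$ and the null law $Q_j'=\mathcal N(0,(1+\varepsilon)\sigma'^2)$ of $y_j$.

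Since $\delta\log d\to0$, each of these laws has density ratio $1+o(1)$ to its version at $\sigma$ within $4\sqrt{\log d}$ true standard deviations of zero. Both versions put mass at most $d^{-6}$ outside that range. Because $z_\zeta\le\sqrt{2\log d}$, the acceptance region lies inside it. Therefore $\zeta(\sigma')=(1+o(1))\zeta$, and
$$Q_j'(\psi_j;A_j)\ge(1-o(1))\,Q_j(\psi_j;A_j),\qquad Q_j'(1-\psi_j;A_j^c)\le(1+o(1))\,Q_j(1-\psi_j;A_j^c)+d^{-6}.$$

Substituting in (10) gives, for each value of $e_j$,
$$v_j(\sigma')\le(1+o(1))\,\tilde v_j(\sigma)+2d^{-6}D_j,\qquad D_j=\frac{\psi_j\mathbf 1\{j\notin\mathcal R\}}{Q_j(\psi_j;A_j)},$$
with $D_j=0$ if the denominator vanishes. For null $j$ we have $\mathbb ED_j\le1$, because $A_j$ is determined by $S_j^+$. Since $v_j(\sigma')\le2$, replacing the law of $e_j$ by its true law costs a further factor $1+o(1)$ and an additive $2d^{-6}$.

Sum over $j$, and apply Markov's inequality to the sum of the $D_j$ terms over all null $j$ and all $L\le d$ procedures. Uniformly in $l$,
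$$\sup_{\sigma'\in\mathcal I}\widehat V_0(\sigma')\le(1+o(1))\widetilde V_0+o_{\mathbb P}(1),\qquad
\sup_{\sigma'\in\mathcal I}\widehat V_1(\sigma')\le(1+o(1))\sum_{j\in\mathcal H_1}\mathbb E_\eta\phi_j+o(1).$$
The true acceptance threshold is $z_\zeta\hat\sigma/\sigma=z_\zeta+o(1)$, so the last sum is $o_{\mathbb P}(r)$ as in Corollary 3.1. The bounds (12) hold for every $\sigma'\in\mathcal I$, and (13) controls $\widetilde V_0$. Hence $\overline V_*\le V+o_{\mathbb P}(1)R$ uniformly over models with $R\ge r$. The first claim gives the matching lower bound. ∎
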